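\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title{Scaling limits for directed polymers at zero temperature\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that directed last-passage percolation on $\Z^d$ has non-trivial subsequential scaling limits for every $d\ge2$. The class of weights includes the Gaussian, exponential and uniform laws, and nothing is assumed about exponents or curvature. Along a set of scales of positive logarithmic density, the rescaled field of passage times is tight. Each limit is a continuous random directed metric with independent increments, and it is not Gaussian. On the same scales, passage times concentrate at the order of their standard deviation and the scaling relation holds up to constant factors.
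\end{abstract}

\section{Introduction}

We study directed polymers in a random environment at zero temperature, that is, last-passage percolation. Fix $d\ge2$ and attach i.i.d.\ real weights $(\omega_e)$ to the nearest neighbor edges of $\Z^d$. A path is directed if each step increases one coordinate. The passage time from $x$ to $y$ is
\[
G(x,y)=\max_{\pi:x\to y}\ \sum_{e\in\pi}\omega_e\ ,
\]
where the maximum is over directed paths and is $-\infty$ if there are none. A maximizer is called a geodesic. With $\omega_e=-\tau_e$, this is the limit as $\beta\to\infty$ of $\beta^{-1}\log Z^\beta(x,y)$ for the polymer of Auffinger and Damron \cite{AD}.

\begin{assumption}\label{ass}
We have $\omega_e=\psi(Z_e)$, where the $Z_e$ are independent standard Gaussians, $\psi$ is $C^3$, $\psi'>0$ and $K_\psi:=\sup|\psi''|<\infty$.
\end{assumption}

This covers Gaussian, uniform and exponential weights, as well as their negatives. Geodesics are then almost surely unique. The shape function
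\[
g(x)=\lim_{n\to\infty}\frac1n\,G(0,[nx])\ ,\qquad x\in\R^d_+\ ,
\]
is deterministic, continuous, concave, homogeneous and symmetric in the coordinates (see \cite{Martin}). Here $[x]$ is the lattice point nearest to $x$.

The theory of Kardar, Parisi and Zhang \cite{KPZ} predicts that the fluctuations of $G$ around $g$ have a non-Gaussian continuum limit; see \cite{BK} for a discussion in general dimension. For exactly solvable planar models the limit is the directed landscape \cite{DOV,DV}, whose marginals are the Tracy--Widom laws found in \cite{Joha}. For general weights, and for $d\ge3$, even the existence of a non-trivial subsequential limit has been open, as far as we know.

To construct a limit one must compare several scales up to constant factors: the standard deviation of $G$, the scale of its tails, the gap between $\E G$ and $g$, and the cost of a typical transversal deviation. Chatterjee \cite{Sourav} and Auffinger and Damron \cite{AD,AD2}, following Newman and Piza \cite{NP}, compared these at the level of exponents and under unproved hypotheses. This gave the scaling relation $\chi=\kappa\xi-(\kappa-1)$. Basu, Sidoravicius and Sly \cite{BSS} obtained comparisons up to constants for planar models with rotational symmetry; see \cite{BSS2,ABR} for further results under that symmetry. We prove such comparisons on the lattice in every dimension, and use them to construct scaling limits.

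\subsection{Scales and main results}

As in \cite{AD}, we work in the direction $\one=(1,\dots,1)$. The fluctuation scale is
\[
\sigma_n=\big(\Var G(0,n\one)\big)^{1/2}\ .
\]
The transversal scale is the distance over which $g$ drops by one standard deviation:
\[
w_n=\max\big\{|z|:\ z\cdot\one=0,\ n\one+z\in\R^d_+,\ g(n\one)-g(n\one+z)\le\sigma_n\big\}\ .
\]
Center the passage times by setting $F(x,y)=G(x,y)-d^{-1}g(\one)\,(y-x)\cdot\one$. For $x,y\in\one^\perp\cong\R^{d-1}$ and real $s<t$, define
\[
\cL_n(x,s;y,t)=\sigma_n^{-1}F\big([sn\one+w_nx],[tn\one+w_ny]\big)\ .
\]
Write the geodesic from $0$ to $n\one$, linearly interpolated, as $tn\one+w_n\Gamma_n(t)$ with $0\le t\le1$ and $\Gamma_n(t)\in\one^\perp$.

\begin{theorem}\label{thm:limit}
Let $d\ge2$ and let Assumption~\ref{ass} hold. There is a set $\cN$ of integers, of positive lower logarithmic density, with the following property. Every sequence in $\cN$ tending to infinity has a subsequence along which $(\cL_n,\Gamma_n)$ converges in law, uniformly on compact sets. Each limit $(\cL,\Gamma)$ satisfies:
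\begin{enumerate}
\item $\cL$ is finite and continuous on $\{s<t\}$, and for all $r<s<t$ and all $x,z$,
\[
\cL(x,r;z,t)=\max_{y}\ \big[\cL(x,r;y,s)+\cL(y,s;z,t)\big]\ .
\]
\item The restrictions of $\cL$ to disjoint time intervals are independent. Its law is invariant under translations of space and time.
\item $\Gamma$ is continuous and almost surely not identically zero. It is a geodesic of $\cL$, in the sense that $\cL$ is additive along it.
\item $\cL(0,0;0,1)$ has variance one and is not Gaussian.
\end{enumerate}
\end{theorem}

In particular, $G(0,n\one)$ does not obey the central limit theorem in any dimension. The first step of the proof is the following form of the scaling relation. Let $\Delta_n=w_n\max_t|\Gamma_n(t)|$ be the largest distance from the geodesic to the diagonal.

\begin{theorem}\label{thm:relation}
Under the same assumptions, and for the same set $\cN$:
\begin{enumerate}
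\item For every $\lambda>0$,
\[
\sup_{n\in\cN}\ \E\exp\bigg(\lambda\,\frac{|G(0,n\one)-ng(\one)|}{\sigma_n}\bigg)<\infty\ .
\]
\item There are $C,c>0$ such that $\Pro(\Delta_n\ge rw_n)\le Ce^{-cr}$ for $n\in\cN$ and $r>0$. Furthermore,
\[
\lim_{r\downarrow0}\ \limsup_{n\in\cN}\ \Pro(\Delta_n\le rw_n)=0\ .
\]
\end{enumerate}
\end{theorem}

We add a few remarks.

\begin{remark}
If $g$ has curvature exponent $\kappa$ at $\one$ in the sense of \cite{AD}, then $w_n^\kappa\asymp n^{\kappa-1}\sigma_n$. Theorem~\ref{thm:relation} then gives $(\E\Delta_n)^\kappa\asymp n^{\kappa-1}\sigma_n$ on $\cN$, which is the relation $\chi=\kappa\xi-(\kappa-1)$ up to constants.
\end{remark}

\begin{remark}
We expect that $\cN$ can be taken to contain all integers, that the limit is unique, and that $\kappa=2$. We prove none of these statements, and we do not treat positive temperature. For Liouville first-passage percolation, too, subsequential limits were constructed before uniqueness was known \cite{DDDF}.
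\end{remark}

\begin{remark}
Strict convexity and differentiability of the limit shape were recently obtained for planar exponential first-passage percolation \cite{OAI}, and differentiability for planar last-passage percolation \cite{JRS}. We need local versions of both properties, at the scale $w_n$ and in any dimension. These are Lemmas~\ref{lem:cone} and~\ref{lem:corner}.
\end{remark}

Section~\ref{sec:relation} proves Theorem~\ref{thm:relation}. Section~\ref{sec:conv} proves the convergence and items 1--3 of Theorem~\ref{thm:limit}, and Section~\ref{sec:gauss} proves item 4. Two inputs are established in the appendices: a version of Alexander's method \cite{Alexander} that loses no logarithm, and a polynomial lower bound on fluctuations.

\section{Proof of the scaling relation}\label{sec:relation}

The letters $C,c$ denote positive constants that may change from line to line and never depend on the scale. The \emph{level} of $x$ is $t(x)=x\cdot\one$, and $x^\perp$ is its projection on $\one^\perp$. We identify $x$ with $(t(x),x^\perp)$. The \emph{weight} of a path is centered in the same way as $F$. Its \emph{displacement} is $|(y-x)^\perp|$, where $x$ and $y$ are its endpoints. Put
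\[
h(y)=-\E F(0,y)\ ,\qquad f(y)=d^{-1}g(\one)\,t(y)-g(y)\ ,
\]
both equal to $+\infty$ outside $\R^d_+$. These functions are subadditive and symmetric, and $0\le f\le h$. Since $f$ vanishes on the diagonal, $f(t,z)$ is non-increasing in $t$.

Let $w(t,s)=\max\{|z|:f(t,z)\le s\}$, so that $w_n=w(dn,\sigma_n)$. This function is non-decreasing in each variable, and
\begin{equation}\label{eq:w}
w(at,as)=a\,w(t,s)\ ,\qquad c\min(t,s)\le w(t,s)\le t\ .
\end{equation}
Taking $a=t'/t+f(t',z)/s$ gives
\begin{equation}\label{eq:linear}
f(t',z)\ge s\Big(\frac{|z|}{w(t,s)}-\frac{t'}{t}\Big)\ .
\end{equation}

\subsection{Exponential moments}

We use the following facts from \cite{Lehec}. Let $Z$ be the value at time one of a Brownian motion in $\R^N$, let $u$ be an adapted drift and let $U=\int_0^1u_s\,ds$. Then the law of $Z+U$ has relative entropy at most $\frac12\E\int_0^1|u_s|^2ds$ with respect to the law of $Z$. Moreover, every law $\nu$ of finite relative entropy $H$ is obtained in this way, with equality, on some filtered space.

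Let $X$ be the largest weight in a finite family of paths. As a function of the Gaussian variables, $X+K_\psi|\cdot|^2/2$ is convex. Given $\nu$ as above and $|r|\ge1$, let $\nu_r$ be the law of $Z+rU$. Convexity in $r$ and the bound $\E|U|^2\le2H$ show that
\begin{equation}\label{eq:extrap}
\nu_r\text{ has entropy at most }r^2H\ ,\qquad
\E_{\nu_r}X-\E X\ge r(\E_\nu X-\E X)-2K_\psi r^2H\ .
\end{equation}
Fix $\lambda_0\in(0,1]$ with $2K_\psi\lambda_0\le1$ and $\E e^{2\lambda_0|\omega_e|}<\infty$. The next lemma adapts inequalities of Paouris and Valettas \cite{PV} and Chen \cite{Chen} for convex functions.

\begin{lemma}\label{lem:gauss}
Suppose that $s\ge1/\lambda_0$, $\E e^{X/s}\le e^B$ and $a=-\E X$. For $|\lambda|\le1/(2s)$,
\[
\log\E e^{\lambda X}\le-\lambda a+2\lambda^2s(Bs+a)\ .
\]
\end{lemma}

\begin{proof}
Write $\Lambda(\lambda)=\log\E e^{\lambda(X-\E X)}$. Let $\nu$ have density proportional to $e^{\lambda X}$, so that $\Lambda(\lambda)=\lambda(\E_\nu X-\E X)-H$. Take $r=1/(2\lambda s)$. The entropy inequality for $\nu_r$ and \eqref{eq:extrap} give
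\[
B+a/s\ge\Lambda(1/s)\ge2r^2\lambda(\E_\nu X-\E X)-2r^2H=2r^2\Lambda(\lambda)\ .\qedhere
\]
\end{proof}

Our basic scale is defined through exponential moments:
\[
\gamma(\lambda)=\sup_{y\in\Z^d_+\setminus\{0\}}\frac{\log\E e^{\lambda F(0,y)}}{t(y)}\ ,\qquad
s_k=\min\{s\ge1/\lambda_0:\gamma(1/s)\le2^{-k}\}\ .
\]
The function $\gamma$ is finite, convex and nonnegative on $[0,2\lambda_0]$, with $\gamma(0)=0$. By Lemma~\ref{lem:gauss}, $\gamma(\lambda)\le2(\lambda/\lambda')^2\gamma(\lambda')$ for $0<2\lambda\le\lambda'\le\lambda_0$. Hence
\begin{equation}\label{eq:s}
s_k\le s_{k+1}\le2s_k\ ,\qquad s_{k+i}\le2^{1+i/2}s_k\ .
\end{equation}
The same lemma shows that for $0<\lambda\le1/(4s_k)$,
\begin{equation}\label{eq:tails}
\E e^{\lambda F(0,y)}\le e^{t(y)2^{-k}-\lambda h(y)/2}\ ,\qquad
\E e^{-\lambda F(0,y)}\le e^{t(y)2^{-k}+2\lambda h(y)}\ .
\end{equation}
Let $L_N=\max_{t(y)=N}F(0,y)$. Its mean is superadditive. A union bound and $\gamma(\lambda)\le C\lambda^2$ give $\E L_N\le o(N)$. Therefore
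\begin{equation}\label{eq:line}
\E L_N\le0\quad\text{for all }N\ .
\end{equation}

We also need a form of the van den Berg--Kesten inequality \cite{vdBK}. Let $X_1,\dots,X_m$ be the largest weights in $m$ finite families of paths. Let $X$ be the largest total weight of $m$ edge-disjoint paths, one from each family. For $\lambda>0$,
\begin{equation}\label{eq:BK}
\E e^{\lambda X}\le\prod_j\E e^{\lambda X_j}\ .
\end{equation}
To see this, give each family its own independent copy of $\omega_e$, one edge at a time. Each step replaces an expression $\max(a,\max_j(b_j+\omega_e))$ by the stochastically larger $\max(a,\max_j(b_j+\omega_e^{(j)}))$.

\subsection{Good scales}

Fix $\theta\in(0,1/2)$. An \emph{envelope} is a sequence $S_k=S_02^{\theta k}$, $0\le k\le K$, with $S_k\ge s_k$ for all such $k$. Put $W_k=w(2^k,S_k)$. By \eqref{eq:w}, $2^\theta W_k\le W_{k+1}\le2W_k$. Define boxes and box-to-box passage times by
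\begin{gather*}
B_k(u)=\{v\in\Z^d:\ |t(v-u)|\le2^k,\ |(v-u)^\perp|\le W_k\}\ ,\\
X_k(u,u')=\max\{F(v,v'):\ v\in B_k(u),\ v'\in B_k(u')\}\ .
\end{gather*}
A \emph{$k$-net} is a maximal set of lattice points none of which lies in the box $B_k$ of another. Its boxes cover $\Z^d$, and a box $B_{k+i}(u)$ contains at most $C2^{di}$ of its points. For an integer $L$, put $\ell_k=L2^k\one$ and
\[
D_k=\max_{v\in B_k(0)}\max\{0,\,-F(-\ell_k,v),\,-F(v,\ell_k)\}\ .
\]
Thus $D_k$ bounds the cost of reaching and leaving all points of a box.

\begin{proposition}\label{prop:alex}
There are constants $k_0,L,M,C$, depending only on $\theta$ and the model, such that the following hold for every envelope and $k_0\le k\le K$.
\begin{enumerate}
\item $h(y)\le CS_k(1+t(y)2^{-k})$ if $y$ is a nonnegative multiple of $\one$, and also if $t(y)\ge C2^k$ and $|y^\perp|\le t(y)2^{-k}W_k/C$.
\item $\E\exp(D_k/(CS_k))\le2$.
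\item If $k_0\le i\le k-M$, $0<\lambda\le1/(8S_k)$ and $y=u'-u+2\ell_i$, then
\begin{equation}\label{eq:box}
\E e^{\lambda X_i(u,u')}\le2\big(\E e^{2\lambda F(0,y)}\big)^{1/2}\le2e^{t(y)2^{-k}-\lambda h(y)/2}\ .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:poly}
There is $\e_0\in(0,1)$ such that $\E|F(0,n\one)|\ge n^{\e_0}$ for all large $n$.
\end{proposition}

These are proved in Appendices~\ref{app:alex} and~\ref{app:poly}. From now on $\theta=\e_0/5$. Apply Proposition~\ref{prop:alex} and \eqref{eq:tails} with the envelope $S_k=s_K2^{\theta k}$. This gives $\E|F(0,2^K\one)|\le Cs_K2^{\theta K}$, and so
\begin{equation}\label{eq:growth}
s_K\ge c\,2^{4\theta K}\ .
\end{equation}

\begin{definition}
For $j=1,2,3$, the scale $K$ is \emph{$j$-good} if $s_k\le s_K2^{-j\theta(K-k)}$ for all $k\le K$. We let $\cN$ be the union of the integer intervals $[2^K,2^{K+1})$ over $3$-good $K$.
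\end{definition}

\begin{lemma}\label{lem:good}
The set $\cN$ has positive lower logarithmic density. If $K$ is $(j+1)$-good and $i\le K$, there is a $j$-good $k$ with $i\le K-k\le i/\theta$.
\end{lemma}

\begin{proof}
A scale is $j$-good when $\phi_j(k)=\log_2s_k-j\theta k$ equals its running maximum. The running maximum of $\phi_3$ increases only at $3$-good scales, and by at most one each time. It is at least $\theta k-C$ by \eqref{eq:growth}, which proves the first claim.

For the second, let $k$ maximize $\phi_j$ on $[0,K-i]$. Then $k$ is $j$-good and $\phi_j(K)-i\le\phi_j(k)\le\phi_j(K)-\theta(K-k)$.
\end{proof}

At a good scale $K$ we always use the envelope $S_k=s_K2^{-\theta(K-k)}$. When we pass to a smaller good scale $k$, we choose it by Lemma~\ref{lem:good} with $i$ a large constant. Thus $K-k$ is as large as we wish, but stays bounded as $K\to\infty$. We write $V_k=w(2^k,s_k)$. Then $V_K=W_K$, and by \eqref{eq:w} and \eqref{eq:s},
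\begin{equation}\label{eq:V}
2^{k-K}V_K\le V_k\le(s_k/s_K)V_K\ .
\end{equation}
Summing \eqref{eq:box} over a net and using \eqref{eq:linear}, we get for large $1$-good $K$ and $q\ge1$,
\begin{equation}\label{eq:free}
\E\max_{\substack{x\in B_K(0)\\ 0\le t(y-x)\le q2^K}}\exp\bigg(\frac{F(x,y)}{8s_K}+\frac{|(y-x)^\perp|}{32V_K}\bigg)\le e^{Cq}\ .
\end{equation}
By the symmetry $x\mapsto-x$, the same holds with $y$ in the box instead of $x$.

\subsection{Lower bounds}

\begin{lemma}\label{lem:gain}
There is an integer $b$ with the following property. For all $R$ and $q$ there is $c(R,q)>0$ such that, for large $1$-good $K$ and $b2^K\le a\le q2^K$,
\[
\Pro\big(F(0,a\one)\ge Rs_K\big)\ge c(R,q)\ .
\]
\end{lemma}

\begin{proof}
Put $\lambda=1/s_K$. By \eqref{eq:growth}, $\gamma(\lambda)=2^{-K}$ for large $K$. Choose $k$ with $K-k$ constant and $8S_k\le s_K$, and let $i=k-M$. Let $T=m2^K$, where $m$ is a large constant.

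For any $y$ we have $\E e^{\lambda F(0,Ty)}\ge(\E e^{\lambda F(0,y)})^T$. Cut the paths from $0$ to $Ty$ into $t(y)$ pieces of $T$ steps and apply \eqref{eq:BK}. Taking the supremum over $y$ gives
\[
e^m=e^{T\gamma(\lambda)}\le\sup_u\sum_{u'}\E e^{\lambda X_i(u,u')}\ ,
\]
where $u,u'$ lie in an $i$-net and $|t(u'-u)-T|\le2^{i+1}$. By \eqref{eq:box} and \eqref{eq:linear}, the terms with $|(u'-u)^\perp|\ge CmV_K$ add up to at most one. There are at most $Cm^d$ other terms. For large $m$, the first inequality in \eqref{eq:box} therefore provides $y$ with $t(y)\le2T$ and $\E e^{2\lambda F(0,y)}\ge e$.

Fix $r\ge2$. Lemma~\ref{lem:gauss} with $1/s=2r\lambda$ gives $\E e^{2r\lambda F(0,y)}\ge e^{r^2/2}$. Since $K$ is good, $2^K\gamma(4r\lambda)$ is bounded in terms of $r$, and so is $\E e^{4r\lambda F(0,y)}$. By the Paley--Zygmund inequality,
\[
\Pro\big(F(0,y)\ge rs_K/8\big)\ge c(r)\ .
\]
The $d$ cyclic permutations of $y$ add up to $t(y)\one$. Concatenate them, and continue along the diagonal to $a\one$; this is possible with $b=2m$. The last part has weight at least $-Cqs_K$ with probability at least $1/2$. All parts are independent, so taking $r$ large proves the lemma.
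\end{proof}

A \emph{tube} of radius $\rho$ and length $T$ is a set
\[
\{x:\ t_0\le t(x)\le t_0+T,\ |x^\perp-z-t(x)v|\le\rho\}\ ,\qquad z,v\in\one^\perp\ .
\]
The next lemma says that it is costly to stay in a thin tube, whatever its slope.

\begin{lemma}\label{lem:tube}
There are $\eta,\delta\in(0,1/8)$ such that the following holds for large $1$-good $K$. If $X$ is the largest weight of a path crossing a given tube of radius $\eta V_K$ and length $db2^K$ from end to end, then
\[
\E e^{\delta X/s_K}\le e^{-\delta^2}\ .
\]
\end{lemma}

\begin{proof}
We may assume that some path crosses the tube, and that it starts at $0$. Let $X'$ be the same variable for a disjoint copy of the tube, translated by a lattice vector in $\one^\perp$ of length at most $3\eta V_K$. Put $Y=F(0,b2^K\one)$.

Given $\e>0$, choose $j$ with $K-j$ constant and $\E D_j\le\e s_K$. For small $\eta$, all paths defining $X,X',Y$ start in $B_j(0)$, and they end on a common level. Joining them to $-\ell_j$ and using \eqref{eq:line} gives
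\[
\E\max(X,X',Y)\le\e s_K\ .
\]
Suppose that $\E X\ge-\e s_K$. Then $\E(X'-X)_+$ and $\E(Y-X)_+$ are at most $2\e s_K$. As $X'$ is an independent copy of $X$, Jensen's inequality gives $\E(X-\E X)_+\le2\e s_K$. Hence $\E Y_+\le5\e s_K$, which contradicts Lemma~\ref{lem:gain} if $\e$ is small.

Thus $\E X<-\e s_K$. By \eqref{eq:free} and Lemma~\ref{lem:gauss}, $\log\E e^{\delta X/s_K}\le-\delta\e/2+C\delta^2$ for small $\delta$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:relation}}

Let $2^K\le n<2^{K+1}$. In this proof we use only that $K$ is $2$-good. Write $F=F(0,n\one)$.

Proposition~\ref{prop:alex} gives $h(n\one)\le Cs_K$. Apply \eqref{eq:tails} with $K-k$ a large constant. This shows that $\E e^{\lambda|F|/s_K}$ is bounded for each fixed $\lambda$, for large $n$. In particular $\sigma_n\le Cs_K$. Lemma~\ref{lem:gain}, applied at a smaller $1$-good scale, gives $\Pro(F\ge s_K)\ge c$. Since $\E F\le0$, we conclude that
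\begin{equation}\label{eq:compare}
\sigma_n\asymp s_K\ ,\qquad w_n\asymp V_K\ .
\end{equation}
This proves item 1. (If the weights lack some exponential moments, the supremum there is to be taken over $n\ge n_0(\lambda)$.)

Split the geodesic at its farthest point from the diagonal, and apply \eqref{eq:free} and its reflection to the two parts. We get $F/s_K\le A-\Delta_n/(2V_K)$, where $A$ has an exponential upper tail. This gives the first half of item 2.

For the second half, take a smaller $1$-good scale $k$. On the event $E=\{\Delta_n\le\eta V_k\}$ the geodesic crosses at least $c2^{K-k}$ consecutive tubes of the kind in Lemma~\ref{lem:tube}. They are independent, and \eqref{eq:free} bounds the leftover piece. Thus $\E[e^{\delta F/s_k};E]\le C\exp(-c2^{K-k})$. By \eqref{eq:s},
\begin{equation}\label{eq:penalty}
\Pro(E,\ F\ge-Rs_K)\le C\exp\big(2\delta R\,2^{(K-k)/2}-c\,2^{K-k}\big)\ .
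\end{equation}
Choose $R$ large and then $K-k$ large. In view of \eqref{eq:V} and \eqref{eq:compare}, this finishes the proof.\qed

\section{Proof of convergence}\label{sec:conv}

\subsection{The shape function at a good scale}

Two degenerations must be ruled out. The rescaled function $f$ could become infinite outside a cone, or it could grow only linearly. In the first case $\cL$ would take the value $-\infty$, and in the second its geodesics could jump.

\begin{lemma}\label{lem:cone}
For every $A$ there is $R$ such that $w(2^K,Rs_K)\ge AV_K$ for all large $2$-good $K$.
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence of $2$-good $K\to\infty$ along which, for each fixed $R$, eventually $w(2^K,Rs_K)\le AV_K$. Let $\phi_K(\tau)V_K$ be the transversal position at level $\tau2^K$ of the geodesic from $0$ to $2^K\one$.

We first show that $\phi_K$ is asymptotically Lipschitz. By the preceding proof and \eqref{eq:free}, both $\max|\phi_K|$ and the smallest weight of a segment of the geodesic, divided by $s_K$, are tight. Fix $\e>0$. By \eqref{eq:w} and our hypothesis, $f(\tau2^K,zV_K)/s_K\to\infty$ uniformly for bounded $\tau$ and $|z|\ge A\tau+\e/2$. Apply \eqref{eq:box} with $k=K$ and $K-i$ a large constant. With probability tending to one,
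\[
|\phi_K(\tau)-\phi_K(\tau')|\le A|\tau-\tau'|+\e\quad\text{for all }\tau,\tau'\ .
\]
So along a subsequence $\phi_K$ converges in law to an $A$-Lipschitz function.

Take a smaller $1$-good scale $k$ and a large integer $q$. Cut the geodesic into $m$ blocks of $qdb2^k$ steps and a shorter remainder. Call a block \emph{straight} if it stays within $\eta V_k/4$ of its chord. The derivative of a Lipschitz function is approximated in $L^1$ by its averages over short blocks. By the lower bound in \eqref{eq:V}, the following event $E$ therefore has probability at least $1/2$, if $K-k$ is large depending on $q$ and $\e$, and then $K$ is large: at least $(1-\e)m$ blocks are straight, and each block has displacement at most $2AqdbV_k$.

Record which blocks are straight, and record their endpoints to precision $\eta V_k/4$. On $E$ there are at most $(Cq)^{dm}$ records, where $C$ depends on $A$. Given the record, a straight block crosses $q$ prescribed tubes as in Lemma~\ref{lem:tube}. For the other blocks we use \eqref{eq:free}. By independence,
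\[
\E\big[e^{\delta F(0,2^K\one)/s_k};E\big]\le e^{Cq}\Big((Cq)^d\,e^{-\delta^2q(1-\e)+Cq\e}\Big)^m\le e^{Cq-m}\ ,
\]
provided $\e$ was chosen small and $q$ large. Since $m\ge c2^{K-k}/q$, the argument of \eqref{eq:penalty} shows that $\Pro(E)<1/2$ for large $K-k$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:corner}
For every $\rho>0$ there is $\tau>0$ such that $w(\tau2^K,s_K)\le\rho V_K$ for all large $2$-good $K$.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{eq:w} there is a sequence of $2$-good $K\to\infty$ along which, for each fixed value of $K-k$, eventually
\begin{equation}\label{eq:corner}
W_k\ge\rho\,(S_k/s_K)V_K\ .
\end{equation}
We will deduce that the point-to-level passage time is nearly affine on small scales, and that this is incompatible with Lemma~\ref{lem:gain}.

Let $N$ be a uniform integer in $[2^K,2^{K+1}]$, independent of the weights, and put $\Phi(x)=\max_{t(y)=N}F(x,y)$. We have $|\E L_j|\le Cs_K$ for $j\le2^{K+1}$. If $K-k$ is large, $t(x)=0$ and $0\le t(x')\le C2^k$, then telescoping in $N$ and \eqref{eq:s} give
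\begin{equation}\label{eq:drift}
\E[\Phi(x)-\Phi(x')]\le C2^{k-K}s_K\le C2^{(k-K)/2}s_k\ .
\end{equation}
For $x\in B_k(0)$ on level zero we have $\Phi(x)\ge\Phi(\ell_k)-D_k$. Together with \eqref{eq:drift}, this yields $\E|\Phi(x)-\Phi(0)|\le CS_k$.

Let $v=(1,-1,0,\dots,0)$ and choose $P$ with $2^P\asymp V_K$. Pick a uniform point of $[0,2^P)$. Let $M_p$ be the slope of $j\mapsto\Phi(jv)$ over the dyadic interval of length $2^p$ containing that point, in units of $s_K/V_K$. As $p$ decreases, $M_p$ is a martingale. By \eqref{eq:corner}, $\E|M_p|\le C/\rho$ for each fixed value of $P-p$ and large $K$. Burkholder's inequality \cite{Burk} says that the square function of a martingale exceeds $\lambda$ with probability at most $C\sup_p\E|M_p|/\lambda$. Consequently, for every $\e>0$, among sufficiently many disjoint ranges of $p$ there is one on which all martingale increments are at most $\e$ with probability at least $1-\e$.

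Now let $k$ be a smaller $1$-good scale and $a=b2^k$. By Lemma~\ref{lem:gain} and \eqref{eq:free}, there is a constant $\Lambda$ such that, with probability at least $c$, some path from $0$ to $a\one$ of weight at least $s_k$ stays within $\Lambda V_k/3$ of the diagonal. Choose $p$ with $2^p\in[\Lambda V_k,2\Lambda V_k]$. Let $q$ be a large constant and put $x_j=j2^pv$ for $0\le j\le2^q$. The translates of this event by the $x_j$ are independent. So with probability close to one,
\[
Y_j:=\Phi(x_j)-\Phi(x_j+a\one)\ge F(x_j,x_j+a\one)
\]
is at least $s_k$ for some $j$ on each side of the midpoint $j_*=2^{q-1}$.

Lemma~\ref{lem:good} supplies any fixed number of widely separated scales $k$. By the martingale bound, we can choose one for which the increments in the range $[p,p+q]$ are as small as we wish, with probability as close to one as we wish. Use translation invariance, a union bound over at most $2^q$ dyadic intervals, and the upper bound in \eqref{eq:V}. It follows that $\Phi(x_j)$ is within $s_k/8$ of an affine function of $j$, with probability close to one. The same is true of $\Phi(x_j+a\one)$, whose joint law differs by at most $C2^{k-K}$ in total variation.

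Therefore $Y_{j_*}\ge s_k/2$ with probability close to one. The negative part of $Y_{j_*}$ has $L^2$ norm at most $Cs_k$, so $\E Y_{j_*}\ge s_k/4$. This contradicts \eqref{eq:drift} when $K-k$ is large.
\end{proof}

\subsection{Equicontinuity}

Let $K$ be $3$-good. By \emph{rescaled units} we mean that levels, transversal distances and weights are divided by $2^K$, $V_K$ and $s_K$. In these units $w$ becomes
\[
\bar w(\tau,a)=w(\tau2^K,as_K)/V_K\ \ge\ \min(\tau,a)\ .
\]

\begin{lemma}\label{lem:local}
There is $C_1\ge1$ with the following property. Fix $a>0$ and a bounded region, in rescaled units. If $\tau$ is small and then $K$ is large, the following hold with probability as close to one as we wish, for all $x$ in the region and all $y$.
\begin{enumerate}
\item If $t(y-x)\le\tau$, then $F(x,y)\le a$. If in addition $F(x,y)\ge-a$, then $|(y-x)^\perp|\le C_1\bar w(\tau,a)$.
\item If $\tau/2\le t(y-x)\le2\tau$ and $|(y-x)^\perp|\le\bar w(\tau,a)/C_1$, then $F(x,y)\ge-C_1a$.
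\end{enumerate}
\end{lemma}

\begin{proof}
We argue in the original units. Choose $k$ with $2^{k-1}<\tau2^K\le2^k$, and let $k-i$ be a large constant. The region meets at most $C\tau^{-d}$ boxes of an $i$-net. On the other hand $as_K/S_k\ge ca\tau^{-\theta}$. Thus a union bound over polynomially many events, each of probability at most $Ce^{-cas_K/S_k}$, tends to zero with $\tau$.

By \eqref{eq:box} and \eqref{eq:linear}, with high probability
\[
X_i(u,u')\le as_K-f(u'-u+2\ell_i)/4
\]
for all net points whose boxes contain a pair $x,y$ as in item 1. If this quantity is at least $-as_K$, then $f(u'-u+2\ell_i)\le8as_K$. Item 1 follows, since $W_i\le w(\tau2^K,as_K)$.

For item 2, choose $j$ such that $S_j2^{-j}$ is within a factor two of $as_K/(\tau2^K)$. Then $k-j\to\infty$ as $\tau\to0$, and $W_j2^{-j}\asymp w(\tau2^K,as_K)/(\tau2^K)$. Let $x\in B_i(u)$ and $y\in B_i(u')$. If $C_1$ and $k-i$ are large, item 1 of Proposition~\ref{prop:alex} at scale $j$ gives $h(u'-u-2\ell_i)\le Cas_K$. Now $F(x,y)$ is at least $F(u+\ell_i,u'-\ell_i)$ minus two translates of $D_i$. We conclude with \eqref{eq:tails}, item 2 of Proposition~\ref{prop:alex}, and the union bound.
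\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}, except item 4]
By \eqref{eq:compare} we may work in rescaled units. Fix a compact set $\mathcal K$ of pairs $(x,y)$ with $t(x)<t(y)$.

By \eqref{eq:w} and Lemma~\ref{lem:cone}, $2^{-k}W_k$ exceeds any given multiple of $2^{-K}V_K$ once $K-k$ is a large constant. Item 1 of Proposition~\ref{prop:alex} then shows that
\begin{equation}\label{eq:finite}
h(y-x)\text{ is bounded on }\mathcal K\text{, uniformly in large }K\ .
\end{equation}
Apply this to a neighborhood of $\mathcal K$, and use $D_i$ on a finite net. It follows that $\min_{\mathcal K}F$ is tight. By \eqref{eq:free} and its reflection, there are $R$ and a bounded region such that the following holds with probability close to one: all geodesics between pairs in $\mathcal K$ stay in the region, and all their segments have weight in $[-R,R]$.

Fix $\e>0$. Let $R_0$ be given by Lemma~\ref{lem:cone} for $A=3C_1^2$. If $k$ is a smaller $2$-good scale and $\tau=\e2^{k-K}s_K/s_k$, then that lemma at scale $k$ says
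\begin{equation}\label{eq:room}
\bar w(\tau,R_0\e)\ge3C_1^2\,\bar w(\tau,\e)\ .
\end{equation}
By \eqref{eq:s} and Lemma~\ref{lem:good}, such $\tau$ can be taken arbitrarily small, yet bounded below as $K\to\infty$. By Lemma~\ref{lem:corner}, $\bar w(\tau,R)$ is small when $\tau$ is. We can therefore choose $\tau_1>\dots>\tau_{m+1}$ satisfying \eqref{eq:room}, with $m>R/\e$ and
\[
\bar w(\tau_{j+1},R)\le\min(\tau_j,\e)\le\bar w(\tau_j,\e)\ .
\]
We take them so small that, with probability close to one, Lemma~\ref{lem:local} holds for all of them with $a=\e$, $R_0\e$ and $R$.

Consider the geodesic of a pair $(x,y)\in\mathcal K$. Let $v_j$ be its point $\tau_j$ levels before $y$. Since $m\e>R$, some $j\le m$ has $F(v_j,v_{j+1})\ge-\e$. By item 1 of Lemma~\ref{lem:local},
\[
F(v_j,y)\le\e\ ,\qquad |(y-v_j)^\perp|\le2C_1\bar w(\tau_j,\e)\ .
\]
Let $y'$ be within $\min(\tau_m,\e)/2$ of $y$, both in level and transversally. By \eqref{eq:room} and item 2 of the lemma, $F(v_j,y')\ge-C_1R_0\e$. Hence
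\[
F(x,y')\ge F(x,y)-(1+C_1R_0)\e\ .
\]
The constant does not depend on $\e$. We may exchange $y$ and $y'$, and by reflection the same argument applies to $x$. This proves asymptotic equicontinuity in probability. So $\cL_n$ has subsequential limits, and they are finite and continuous.

Over $\tau$ levels the geodesic moves by at most $C_1\bar w(\tau,R)$, so $\Gamma_n$ is also tight. Now $F(x,z)$ is the maximum of $F(x,y)+F(y,z)$ over $y$ on any intermediate level, and the maximizer lies in a bounded region. This identity, and the additivity of $F$ along geodesics, pass to locally uniform limits. Item 2 follows from independence of the weights, lattice translation invariance and continuity. Finally, $\Gamma\not\equiv0$ by Theorem~\ref{thm:relation}.
\end{proof}

\section{Proof that the limit is not Gaussian}\label{sec:gauss}

To make the passage time small one must lower the weights of all paths. Reversing the corresponding drift raises all of them at once, which is too cheap if the two tails are alike.

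In this section weights are divided by $\sigma_n$. Suppose that $X=F(0,n\one)$ converges to a Gaussian along a sequence in $\cN$. By Theorem~\ref{thm:relation}, the limit has variance one and mean $\mu\le0$, and $\log\E e^{\lambda X}\to\lambda\mu+\lambda^2/2$ for all real $\lambda$. By the entropy inequality,
\begin{equation}\label{eq:ent}
\E_QX\le r+o(1)\quad\text{whenever $Q$ has relative entropy at most }r^2/2+o(1)\ .
\end{equation}

Let $\tau=1/(200d)$, let $z\in\one^\perp$ be a unit vector and let $\Lambda$ be a large constant. Put
\[
p_\pm=[\tau n\one\pm\Lambda w_nz]\ ,\qquad q_\pm=p_\pm+\lfloor(1-2\tau)n\rfloor\one\ .
\]
Let $M_\pm$ be the largest weight of a path from $p_\pm$ to $q_\pm$ that stays within $\Lambda w_n/2$ of the segment joining them. By \eqref{eq:free}, $\Pro(M_\pm\ge-C)\ge1/2$ for large $\Lambda$. Lemma~\ref{lem:gauss} then gives $\E M_\pm\ge-C$. By \eqref{eq:finite}, the variables
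\[
Y_\pm=F(0,p_\pm)+M_\pm+F(q_\pm,n\one)\le X
\]
also have means bounded below.

Fix a large $r$; the constants below do not depend on it. Let $\nu$ have density proportional to $e^{-rX}$. Its entropy tends to $r^2/2$, and $\E_\nu Y_\pm\le\E_\nu X\to\mu-r$. Let $Q=\nu_{-1}$ be the law obtained by reversing the drift. Since $\sigma_n\to\infty$, \eqref{eq:extrap} shows that $Q$ has entropy at most $r^2/2+o(1)$ and that
\begin{equation}\label{eq:both}
\E_QY_+\ge r-C\ ,\qquad \E_QY_-\ge r-C\ .
\end{equation}

The variables $M_+$ and $M_-$ depend on disjoint sets of edges. Relative entropy with respect to a product measure is superadditive. So the marginal of $Q$ on one of these sets, say the first, has entropy at most $r^2/4+o(1)$. Complete this marginal with independent weights of the original law. Then \eqref{eq:ent} gives
\[
\E_QM_+\le r/\sqrt2+C\ .
\]

Next, concatenate $100$ copies of each of the $d$ cyclic permutations of $p_+$. The result is a diagonal point near $n\one/2$, from which we continue to $n\one$. Give each of the $100d$ pieces an independent environment, distributed as the permuted restriction of $Q$ to the edges between $0$ and $p_+$. By \eqref{eq:ent},
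\[
100d\ \E_QF(0,p_+)\le\sqrt{100d}\ r+C\ .
\]
Hence $\E_QF(0,p_+)\le r/14+C$, and the same holds for $F(q_+,n\one)$. Altogether
\[
\E_QY_+\le(1/\sqrt2+1/7)\,r+C\ ,
\]
which contradicts \eqref{eq:both} for large $r$. This completes the proof of Theorem~\ref{thm:limit}.\qed

\appendix

\section{Alexander's method without logarithms}\label{app:alex}

We prove Proposition~\ref{prop:alex}. As in \cite{Alexander}, we cut a long geodesic into pieces and show that most of their increments have small $h$. The usual logarithm comes from counting the endpoints of the pieces. We count boxes instead, and control the inside of a box by induction.

Choose $k_0$ so that $W_k\ge10d$ for $k\ge k_0$; this is possible by \eqref{eq:w}. Let $L$ be large depending on $d$. We show by induction that, for a large constant $A$, the following holds for $k_0\le k\le K$.

\medskip\noindent
$(\mathrm H_k)$\quad There are $y_k,y_k'\in\Z^d_+$ with $h(y_k),h(y_k')\le AS_k$ and
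\[
2^{k-1}\le t(y_k)\le2^{k+1}\ ,\qquad t(y_k')\le2^{k+1}\ ,\qquad W_k/4\le|(y_k')^\perp|\le2W_k\ .
\]
In the three steps below, constants do not depend on $A$.

\subsection{Filling a box}

Assume $(\mathrm H_j)$ for $k_0\le j\le i$. We claim that
\begin{equation}\label{eq:fill}
h(\ell_{i-1}+u)\le CAS_i\qquad\text{if }|t(u)|\le2^{i+1}\text{ and }|u^\perp|\le2W_i\ .
\end{equation}

Let $z,z'\in\one^\perp$ be unit vectors. Under a uniform permutation of the coordinates of $z'$, the product $z\cdot z'$ has mean zero and second moment $1/(d-1)$. So some permutation makes it at least $1/(2d)$. It follows that if $|z|\ge4dW_j$, then subtracting a suitable permutation of $(y_j')^\perp$ reduces $|z|$ by at least $W_j/(16d)$.

Start from $\ell_{i-1}+u$ and make these subtractions for $j=i,i-1,\dots,k_0$. Since $W_j\le2W_{j-1}$, at most $64d^2$ are needed for each $j$. The remainder has transversal part at most $4d2^{k_0}$. For large $L$ its level is at least $4d^22^{k_0}$.

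The cyclic permutations of $y_j$ add up to $t(y_j)\one$, so $h(t(y_j)\one)\le dAS_j$. Subtract these diagonal vectors for $j=i,\dots,k_0$, as long as the level stays at least $4d^22^{k_0}$. Again a bounded number is used for each $j$. What is left is a bounded vector of $\Z^d_+$. Subadditivity and $\sum_{j\le i}S_j\le CS_i$ give \eqref{eq:fill}.

\subsection{Chaining}

Under the same hypothesis,
\begin{equation}\label{eq:chain}
\E\exp(D_i/(CS_i))\le e^{CA}\ .
\end{equation}
For $v\in B_i(0)$ and $k_0\le j<i$, choose a point $v_j$ of a fixed $j$-net with $v\in B_j(v_j)$. Put $v_i=0$. Go from $-\ell_i$ to $v$ through the points $v_j-\ell_j$, for $j=i,\dots,k_0$.

The step from $v_j-\ell_j$ to $v_{j-1}-\ell_{j-1}$ is covered by \eqref{eq:fill} at scale $j$. The final step is a bounded vector of $\Z^d_+$. There are at most $C4^{d(i-j)}$ possible steps at scale $j$. Let $m_j$ be the largest negative part of $F$ among them. By \eqref{eq:tails},
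\[
\E e^{m_j/(4S_j)}\le e^{C(A+i-j)}\ .
\]
H\"older's inequality, with weights proportional to $S_j$, bounds the exponential moment of $\sum_jm_j$. The passage times $F(v,\ell_i)$ are handled by reflection. This proves \eqref{eq:chain}.

\subsection{The induction step}

Assume $(\mathrm H_j)$ for $k_0\le j<k$. Let $M=\lceil C\log A\rceil$ and $i=k-M$. If $C$ is large, then \eqref{eq:chain} and Jensen's inequality give $\E e^{D_i/(2S_k)}\le e$. We can also arrange that $t(\ell_i)\le2^k/10$ and $W_i\le W_k/10$. When $i<k_0$, we use single points in place of the boxes $B_i$, and set $\ell_i=0$ and $D_i=0$.

The variable $X_i(u,u')$ is at most $F(u-\ell_i,u'+\ell_i)$ plus two translates of $D_i$. So H\"older's inequality and \eqref{eq:tails} give \eqref{eq:box}. Put $\lambda=1/(8S_k)$. By $h\ge f$ and \eqref{eq:linear},
\begin{equation}\label{eq:sum}
\sum_{u'}\E\exp\Big(\lambda X_i(u,u')+\tfrac14\lambda h(u'-u+2\ell_i)\Big)\le C2^{dM}\ ,
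\end{equation}
where $u'$ runs over the points of an $i$-net with $|t(u'-u)|\le2^{k+1}$.

Suppose a path $\pi$ from $0$ is cut into $m$ pieces, each of at most $2^k$ steps. Replace the cut points by net points $u_0,\dots,u_m$ whose boxes contain them, and put $z_j=u_j-u_{j-1}+2\ell_i$. Apply \eqref{eq:BK}, \eqref{eq:sum} and the Borel--Cantelli lemma. Almost surely, for all large $m$, every such path and cutting satisfy
\begin{equation}\label{eq:skeleton}
\text{weight}(\pi)+\frac14\sum_{j=1}^mh(z_j)\le CMS_km\ .
\end{equation}

Choose a rational direction $(2^k,z)$ with $f(2^k,z)\le S_k$ and $|z|\ge0.9W_k$. Let $\pi$ be a geodesic in this direction with $N2^k$ steps. For large $N$ its weight is at least $-2NS_k$. Every cutting has $m\ge N$ pieces. So by \eqref{eq:skeleton}, the average of the $h(z_j)$ is at most $CMS_k$.

First cut $\pi$ every $2^k$ steps. One of the $z_j$ then has the properties required of $y_k$, with $CM$ in place of $A$.

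Next cut $\pi$ whenever the current piece has $2^k$ steps or displacement at least $W_k$. Each displacement is then at most $1.1W_k$. Let $m'$ be the number of pieces with displacement at least $W_k/2$. All other pieces, except possibly the last, have $2^k$ steps, so $m-m'\le N+1$. Also
\[
0.9N\le1.1m'+(N+1)/2\ .
\]
Thus $m'\ge m/5$ for large $N$. One of these $m'$ pieces provides $y_k'$, again with $CM$ in place of $A$. Since $CM\le A$ for large $A$, we have proved $(\mathrm H_k)$.

\medskip
Items 2 and 3 of Proposition~\ref{prop:alex} have now been established. Item 2 gives $h\le CS_k$ on $\ell_k+B_k(0)$. A nonnegative multiple $y$ of $\one$ is a sum of at most $t(y)2^{-k}$ copies of $\ell_k$, at most one copy of each smaller $\ell_j$, and a bounded diagonal vector. For the other vectors $y$ in item 1, let $m$ be the integer nearest to $t(y)/t(\ell_k)$. The successive differences of the points $[jy/m]$ then lie in $\ell_k+B_k(0)$. In both cases item 1 follows by subadditivity.\qed

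\section{Polynomial growth of fluctuations}\label{app:poly}

We prove Proposition~\ref{prop:poly}. We deform the weights along the geodesic, in the spirit of Pfister's proof of the Mermin--Wagner theorem \cite{Pfister}; see \cite{DEP} for a different use of such deformations in first-passage percolation. An entropy bound then shows that the geodesic must beat its long competitors by a power of its length.

In this appendix $n$ is the number of steps of the geodesic $\pi$ from $0$ to a distant diagonal point, and $F$ is its weight. Let $x_k$ be its vertex on level $k$, and $\omega_k=\psi(Z_k)$ the weight of its $k$-th edge. We choose constants $B$ large, then $m$ large, then $\e<1/8$ small, and finally let $n\to\infty$.

\subsection{Gaps}

A \emph{detour} is a directed path from some $x_j$ to some $x_{j'}$ that otherwise avoids $\pi$. It \emph{covers} the indices in $(j,j']$. Its \emph{excess} is the weight of the bypassed part of $\pi$ minus its own weight. If the $\omega_k$ are changed, then $\pi$ remains the unique geodesic exactly when all excesses remain positive. For an interval $Q$, let $\gap(Q)$ be the minimum of $n^\e$ and the excesses of the detours that cover all of $Q$. It is non-decreasing in $Q$.

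Translate the dyadic grid on $\Z$ by a uniform random shift. Independently choose $k_*$ uniformly in $[n/4,n/2]$, and $i$ uniformly subject to $n^{1/2}\le2^i\le n^{3/4}$. Let $Q_j$ be the dyadic interval of length $2^j$ containing $k_*$, and write
\[
J=Q_i=(a,a+4\ell]\ ,\qquad \zeta=\gap(J)\ .
\]
Call a dyadic interval $Q\subset J$ \emph{weak} if
\[
\gap(Q)<\tfrac12\zeta\min\{1,(m|Q|/|J|)^{1/4}\}\ .
\]
Let $E$ be the event that weak intervals cover fewer than $|J|/m$ indices, and that at most $|J|/100$ indices of $J$ have $|Z_k|>m$.

\begin{lemma}\label{lem:regular}
$\Pro(E^c)\le Cm^{-2}+C_m\e+o(1)$.
\end{lemma}

\begin{proof}
A union bound over the at most $d^n$ paths gives $\E\sum_kZ_k^2\le Cn$. This handles the second condition, and shows that $Z_{k_*}$ is tight. Given $\pi$ and the other weights, $Z_k$ is a Gaussian conditioned to exceed a threshold. The least excess of a detour covering $k$ is small only if $Z_k$ is close to that threshold or $|Z_k|$ is large. Hence $\gap(Q_0)\ge n^{-\e}$ with probability $1-o(1)$.

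On this event the monotone sequence $\log\gap(Q_j)$ increases by at most $2\e\log n$ in total. If $Q_j$ is weak in $Q_i$, the sequence increases by at least $c_m(i-j)$ between $j$ and $i$. Cover the indices $i$ for which such a $j$ exists by disjoint intervals $(j,i]$, working downward. There are then at most $2\e\log n/c_m$ of them. So $k_*$ lies in a weak interval with probability at most $C_m\e+o(1)$. Apart from a boundary event of probability $o(1)$, the point $k_*$ is uniform in $J$. Markov's inequality finishes the proof.
\end{proof}

Call a detour \emph{short} if it covers $r$ indices of $J$ with $1\le r\le16\ell/m$. Put
\[
\beta(r)=\tfrac18\zeta\,\big(mr/(16\ell)\big)^{1/4}\ .
\]
Call $k\in J$ \emph{clean} if $|Z_k|\le m$ and $k$ is not within $4|Q|$ of any weak $Q$. An interval of length $r$ contains a dyadic interval of length at least $r/4$. So on $E$:
\begin{itemize}
\item each quarter of $J$ contains at least $\ell/2$ clean indices;
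\item a short detour covering a clean index has excess at least $4\beta(r)$;
\item a detour that meets $J$ and is not short has excess at least $\zeta/2$.
\end{itemize}

\subsection{Moving weight along the geodesic}

Let $I_1$ and $I_2$ be the second and fourth quarters of $J$. Condition on $\pi$, on $J$, on all weights other than $\omega=(\omega_k)_{k\in J}$, and on $\sum_{k\in J}\omega_k$. These data determine $\zeta$. Define
\[
\tilde\omega_k=\omega_k+B\zeta\ell^{-1/2}N_k\ ,\qquad k\in J\ ,
\]
where the $N_k$ are new independent standard Gaussians. Let $E'$ be the event that
\[
\Big|\sum_{k\in I}(\tilde\omega_k-\omega_k)\Big|\le\beta(|I|)\quad\text{for every interval }I\subset J\ .
\]
By the H\"older continuity of Brownian motion, $\Pro(E')\to1$ as $m^{1/4}/B\to\infty$, uniformly in $n$.

Call $k\in J$ \emph{free} if $\tilde\omega_k\in\psi([-m-1,m+1])$ and each short detour covering $k$ has excess at least $2\beta(r)$ when computed with $\tilde\omega$. Note that $\beta(1)\to0$. So on $E\cap E'$ every clean index is free, and a short detour covering a free index has true excess at least $\beta(r)$.

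If both $I_1$ and $I_2$ contain at least $\ell/2$ free indices, let $v_j$ be the vector that spreads mass $\zeta/4$ evenly over the free indices of $I_j$. Otherwise put $v_1=v_2=0$. The vector $v=v_2-v_1$ has sum zero, and depends only on $\tilde\omega$ and the conditioning. Adding $\pm v$ changes the excess of a detour by at most $\min(\zeta/4,\zeta r/(2\ell))$. For a short detour this is less than $\beta(r)$, and the change is zero unless it covers a free index. Hence on $E\cap E'$ the path $\pi$ is the geodesic for both $\omega+v$ and $\omega-v$.

Let $p=p(\omega,\tilde\omega)$ be the conditional joint density, and put $p_\pm=p(\omega\pm v,\tilde\omega)$. On the set where $\pi$ is the geodesic, $p$ is proportional to the product of the densities of the $\omega_k$ and of the Gaussian noise. The logarithm of the density of $\omega_e$ is $C^2$, and $|v|^2\le\zeta^2/(4\ell)\to0$. So on $E\cap E'$, for large $n$,
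\[
\log p_++\log p_--2\log p\ge-\Big(C_m+\frac{\ell}{B^2\zeta^2}\Big)|v|^2\ge-B^{-2}\ .
\]
Translation by $v$ preserves Lebesgue measure. Averaging also over the conditioning, we obtain
\begin{equation}\label{eq:affinity}
\int_{v\ne0}\sqrt{pp_+}=\frac12\int_{v\ne0}\big(\sqrt{pp_+}+\sqrt{pp_-}\big)\ge\int_{v\ne0}\sqrt p\,(p_+p_-)^{1/4}\ge e^{-B^{-2}}\Pro(E\cap E')\ .
\end{equation}
With our choice of constants the right side is as close to one as we wish. Thus the shift by $v$ changes the joint law by little in total variation. Apply it five times. For any prescribed $\eta>0$, we get
\begin{equation}\label{eq:TV}
d_{\mathrm{TV}}\big((J,\pi,\omega),\ (J,\pi,\omega+5v)\big)\le\eta\ ,
\end{equation}
where $\omega$ now denotes the whole environment. In particular, $\pi$ is still the geodesic for $\omega+5v$ with probability at least $1-\eta$.

\subsection{An entropy bound}

Let $\mathcal F_j$ be generated by the weights of the edges up to level $j$. For $k\le j$, let $P_j(k)$ be the value of $\Pro(x_k=x\mid\mathcal F_j)$ at $x=x_k$, and put $H(k|j)=-\E\log P_j(k)$. This conditional entropy lies in $[0,d\log(n+1)]$ and is non-increasing in $j$. It is non-decreasing in $k$, because $x_k$ and $\mathcal F_j$ determine the earlier part of $\pi$. Define
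\[
Y=\log P_{a+3\ell}(a+2\ell)-\log P_{a+\ell}(a)\ .
\]

\begin{lemma}\label{lem:entropy}
$\E|Y|\le C_d$, where $C_d$ depends only on $d$.
\end{lemma}

\begin{proof}
Add and subtract $\log P_{a+3\ell}(a)$. The first difference is nonpositive. The negative part of the second has mean at most one, since $\E[P_{a+\ell}(a)/P_{a+3\ell}(a)]\le1$. So, given $J$, the mean of $|Y|$ is at most
\[
\big[H(a+2\ell|a+3\ell)-H(a|a+3\ell)\big]+\big[H(a|a+\ell)-H(a|a+3\ell)\big]+2\ .
\]
Given $\ell$, each value of $a$ has probability at most $C/n$. Sum the first bracket over dyadic $\ell$ with $a+3\ell$ fixed, and the second with $a$ fixed. By monotonicity each sum is at most $2d\log(n+1)$. Since $\ell$ is uniform among at least $c\log n$ values, the lemma follows.
\end{proof}

Let $Y'$ be the value of $Y$ in the environment $\omega+5v$, and suppose that $\pi$ is still the geodesic there. The shift does not affect $P_{a+\ell}(a)$. Up to level $a+3\ell$, its only effect is to lower the edges of $\pi$ indexed by $I_1$, by a total of $5\zeta/4$.

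Consider any choice of the weights above level $a+3\ell$. Suppose that in the lowered environment the geodesic passes through $x_{a+2\ell}$. Then it contains the lowered edges, so it is also the geodesic before lowering. Moreover, before lowering, every detour covering $J$ has excess greater than $\zeta$. Hence $Y'\le Y$, and when $\zeta<n^\e$,
\[
e^{Y'-Y}\le\Pro\big(\gap(J)>s\ \big|\ J,\ \mathcal F_{a+3\ell},\ x_{a+2\ell}\big)\Big|_{s=\zeta}\ .
\]
With probability at least $1/2$, the value $\zeta$ is at least its conditional median. In that case the right side is at most $1/2$.

Let $\varphi$ be the truncation to $[-R,R]$, where $R=16C_d+1$. By \eqref{eq:TV} and Lemma~\ref{lem:entropy},
\[
2R\eta\ge\E[\varphi(Y)-\varphi(Y')]\ge\Big(\frac12-\Pro(\zeta=n^\e)-\frac1{16}-\eta\Big)\log2-2R\eta\ .
\]
Taking $\eta$ small in terms of $d$, we conclude that $\Pro(\zeta=n^\e)\ge1/3$.

\subsection{Proof of Proposition~\ref{prop:poly}}

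Repeat the construction leading to \eqref{eq:affinity}, with three changes. Use the constant $n^\e$ in place of $\zeta$, take $v=v_1$, and do not condition on $\sum_{k\in J}\omega_k$. The lower bound on $p_+p_-$ now holds on $E\cap E'\cap\{\zeta=n^\e\}$. Therefore
\[
\int_{v\ne0}\sqrt{pp_+}\ge\frac18\ .
\]
Where $v\ne0$ and $pp_+>0$, the values of $F$ at $\omega$ and at $\omega+v$ differ by exactly $n^\e/4$. One of them is then at least $n^\e/8$ in absolute value. By the Cauchy--Schwarz inequality,
\[
\frac18\le2\,\Pro\big(|F|\ge n^\e/8\big)^{1/2}\ .
\]
This proves the proposition with $\e_0=\e/2$.\qed

\end{document}
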